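# A dimension-free volume gap for manifolds with positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed $n$-manifold with $\mathrm{Ric}\ge n-1$ and volume at least $(1-10^{-6})\operatorname{vol}(S^n)$ is diffeomorphic to $S^n$, in every dimension. We also prove the noncompact analogue, and dimension-free rigidity gaps for Einstein metrics and ancient Ricci flows. The proofs use entropy to control the holonomy of Brownian bridges.

## 1. Introduction

Manifolds are connected and without boundary. Let $\varepsilon(n)$ be the largest number such that $\mathrm{Ric}\ge n-1$ and $\operatorname{vol}(M)>(1-\varepsilon(n))\operatorname{vol}(S^n)$ force a closed manifold $M^n$ to be diffeomorphic to $S^n$. For a complete manifold with $\mathrm{Ric}\ge0$, the asymptotic volume ratio is $\mathrm{AVR}=\lim_{r\to\infty}\operatorname{vol}B(x,r)/\operatorname{vol}B_{\mathbb R^n}(0,r)$.

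**Previous results.**

- Cheeger and Colding [CC], following Perelman's topological theorem [P1], proved that $\varepsilon(n)>0$. They also proved that a complete manifold with $\mathrm{Ric}\ge0$ is diffeomorphic to $\mathbb R^n$ if its AVR is close to $1$. Their constants are not explicit and depend on $n$.
- Munn [Mu] made Perelman's vanishing of homotopy groups explicit. His gaps are superexponentially small in $n$.
- Rigidity gaps depending on $n$ are known for Ricci-flat manifolds (Anderson [A]), positive Einstein manifolds (Honda–Mondello, see [HM]) and ancient Ricci flows (Yokota [Y]). Some sharp values are known in dimensions at most four [HM].
- Li, Miao and Zhang [LMZ] found the sharp Kähler gap $1-2n^n/(n+1)^n$, which stays away from zero as $n\to\infty$. They note that in the Riemannian case even a rough lower bound for $\varepsilon(n)$ is missing when $n\ge4$.

We give an explicit bound that does not depend on the dimension.

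**Theorem A.** *Let $M^n$, $n\ge2$, be closed with $\mathrm{Ric}\ge n-1$. If $\operatorname{vol}(M)\ge(1-10^{-6})\operatorname{vol}(S^n)$, then $M$ is diffeomorphic to $S^n$.*

**Theorem B.** *Let $M^n$, $n\ge3$, be complete with $\mathrm{Ric}\ge0$. If $\mathrm{AVR}\ge1-10^{-6}$, then $M$ is diffeomorphic to $\mathbb R^n$.*

**Theorem C.** *There is an absolute constant $\varepsilon_0>0$ such that the following hold in every dimension.*

1. *A closed manifold with $\mathrm{Ric}=n-1$ and volume at least $(1-\varepsilon_0)\operatorname{vol}(S^n)$ is the round sphere.*
2. *A complete Ricci-flat manifold with $\mathrm{AVR}\ge1-\varepsilon_0$ is Euclidean space.*
3. *A complete ancient Ricci flow $g(s)$, $s\le 0$, with bounded curvature is flat if Perelman's entropy satisfies $\mu(g(s),\tau)\ge-\varepsilon_0$ for all $s$ and $\tau$.*

On a gradient shrinking soliton, $\inf_\tau\mu(g,\tau)$ equals the soliton's entropy [LW]. So every complete nonflat shrinker with bounded curvature has Gaussian density at most $e^{-\varepsilon_0}$.

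Theorem A has the optimal order in $n$. The Einstein product $S^k\times S^k$ has volume ratio tending to $\sqrt{2/e}$, so
$$10^{-6}\le\inf_n\varepsilon(n)\le 1-\sqrt{2/e}\approx0.142 .$$
We do not determine the sharp value of $\varepsilon(n)$.

**Method.** Lemma 1 shows that parallel transport along a Brownian path is almost determined by the endpoints. Lemma 2 is an approximate Poincaré inequality for Brownian bridges. Together they forbid the growth rates $t^{\pm1/2}$ for mean squares of vector fields evolving by heat flow (Proposition 3). The negative rate is excluded to produce enough harmonic functions of degree at most $3/2$. The positive rate is excluded to show that they have no critical points.

The use of eigenfunctions or harmonic functions as coordinates is known from [Pe, CJN]. The relation between Nash entropy and the Fisher metric of the heat kernel appears in [Ba, CK, Ko].

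## 2. Preliminaries

Let $X$ have dimension $N\ge3$ and $\mathrm{Ric}\ge0$. We assume that $X$ is either complete, or a cone $((0,\infty)\times M,\ dr^2+r^2g_M)$ over a closed manifold. Write $\mathrm{AVR}(X)=e^{-\delta}$, with $\delta<\infty$. For a cone this equals $\operatorname{vol}(M)/\operatorname{vol}(S^{N-1})$.

The completed cone is an $\mathrm{RCD}(0,N)$ space [Ke], and its vertex has zero capacity. So in both cases Brownian motion $Z_t$, with generator $\Delta$, stays in $X$ forever.

Let $P_t$ be the heat semigroup, $H_t(x,y)$ its kernel, and $\nu_{x,t}=H_t(x,\cdot)\,d\mathrm{vol}$. When the base point $x=Z_0\in X$ is fixed, write $H_t=H_t(x,\cdot)=e^{-f}$ and $\nu_t=\nu_{x,t}$. There are cutoffs $\chi_j\in C_c^\infty(X)$ with $0\le\chi_j\le1$, $\chi_j\to1$ and $\int|\nabla\chi_j|^2d\nu_t\to0$.

Tensors carry the Hilbert–Schmidt norm. For a field indexed by time $t$, $\|\cdot\|_p$ is its $L^p(\nu_t)$ norm. We use the same notation for random variables, and $\|\cdot\|=\|\cdot\|_2$. For $s<t$, let $K_{s,t}=P_{t-s}:L^2(\nu_t)\to L^2(\nu_s)$. Its adjoint is
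$$K_{s,t}^*w=P_{t-s}(wH_s)/H_t=\mathbb E[w(Z_s)\mid Z_t=\cdot\,].$$
For a probability density $\rho$, put $h(\rho)=-\int\rho\log\rho$ and $J(\rho)=\int|\nabla\rho|^2/\rho$.

We use four standard facts.

**(F1) Heat kernel bounds** [LY, J, JLZ, Ni]. We have $2t\Delta f\le N$, $\frac{d}{dt}h(H_t)=J(H_t)=\int\Delta f\,d\nu_t$, and $\int d(x,\cdot)^2d\nu_t\le2Nt$. With $d=d(x,y)$,
$$(4\pi t)^{-N/2}e^{-d^2/4t}\le H_t(x,y)\le C(N,\delta)\,t^{-N/2}e^{-d^2/5t}.$$

**(F2) Dimension-free inequalities** [BGL, BBG]. We have
$$\operatorname{Var}_{\nu_t}u\le2t\int|\nabla u|^2d\nu_t,\qquad (P_tu(z))^2\le e^{d(x,z)^2/2t}P_t(u^2)(x).$$
Also, $K_{s,t}:L^q\to L^p$ is a contraction when $1<q<p$ and $(p-1)/(q-1)=t/s$. By duality,
$$K_{s,t}\text{ and }K_{s,t}^*\text{ are contractions from }L^2\text{ to }L^{1+t/s}.\tag{1}$$
Itô's isometry gives
$$\operatorname{Var}_{\nu_t}(P_{T-t}u)=2\int_0^t\!\!\int|\nabla P_{T-s}u|^2d\nu_s\,ds.\tag{2}$$
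By the Poincaré inequality, this quantity divided by $t$ is nondecreasing. Hence
$$\operatorname{Var}_{\nu_s}(K_{s,t}u)\le(s/t)\operatorname{Var}_{\nu_t}u.\tag{3}$$

**(F3) The sharp logarithmic Sobolev inequality** [BKT]. If $\sqrt\rho\in W^{1,2}$ and $\tau>0$, then
$$h(\rho)\ge\tfrac N2\log(4\pi e\tau)+\tfrac N2-\tau J(\rho)-\delta.$$
Together with (F1), this bounds the Nash entropy at every base point:
$$-\delta\le\mathcal N(t):=h(H_t)-\tfrac N2\log(4\pi et)\le0.\tag{4}$$

**(F4) Damped parallel transport** [Hs]. Let $W_{s,t}:T_{Z_t}X\to T_{Z_s}X$ be stochastic parallel transport damped by $\mathrm{Ric}$. It depends only on the path over $[s,t]$, has operator norm at most $1$, and satisfies $W_{s,t}=W_{s,r}W_{r,t}$. If $(\partial_t+\Delta)U_t=0$, then $W_{0,t}\nabla U_t(Z_t)$ is a local martingale. In particular, for bounded Lipschitz $u$,
$$\nabla P_tu(x)=\mathbb E[W_{0,t}\nabla u(Z_t)].$$

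**Two energy estimates.** Write $\Box=\partial_t-\Delta$. If $F\ge0$ is smooth and $\Box F\ge0$, comparison with the Dirichlet heat kernels of an exhaustion gives
$$F_t\ge P_{t-s}F_s+\int_s^tP_{t-r}(\Box F_r)\,dr.$$

First let $w_t$ be a function with $\Box(wH)=0$, or a vector field with $\Box(wH)=-\mathrm{Ric}(wH)$, and suppose $|w|\le L$. Then $\Box(|w|^2H)\le-2|\nabla w|^2H$. Taking $F=(L^2-|w|^2)H$ gives
$$|w_t|^2H_t+2\int_s^tP_{t-r}(|\nabla w_r|^2H_r)\,dr\le P_{t-s}(|w_s|^2H_s).\tag{5}$$

Next put $S_t=2t\nabla^2f-g$ and $F=t(N-2t\Delta f)H\ge0$. Bochner's formula gives $\Box F=(|S_t|^2+4t^2\mathrm{Ric}(\nabla f,\nabla f))H$. Hence
$$\int_0^T\|S_t\|^2dt\le\int_X F_T=-2T^2\mathcal N'(T).$$
Dividing by $T^2$ and integrating in $T$ gives a form of Ni's entropy estimate [Ni]:
$$\int_0^\infty\|S_t\|^2\,\frac{dt}t\le2\delta.\tag{6}$$

## 3. Entropy controls holonomy

Define
$$A_{s,t}=\mathbb E[W_{s,t}\mid Z_s,Z_t],\qquad D(s,t)=N-\mathbb E|A_{s,t}|^2\ge0.$$
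If $[s,t]\subset[s',t']$, the Markov property gives $A_{s',t'}=\mathbb E[W_{s',s}A_{s,t}W_{t,t'}\mid Z_{s'},Z_{t'}]$. Therefore $D(s,t)\le D(s',t')$.

For $v\in T_xX$ define a vector field $\omega^v_t$ and a function $\xi^v_t$ by
$$\omega_t^v(Z_t)=A_{0,t}^*v,\qquad \xi_t^v(y)=\langle\nabla_x\log H_t(x,y),v\rangle.$$
We have $|\omega_t^v|\le|v|$. By Itô's formula, $\omega^vH$ solves $\Box(\omega^vH)=-\mathrm{Ric}(\omega^vH)$ weakly. So it is smooth, and (5) applies to $\omega^v$.

For $u\in C_c^\infty(X)$ and $0<t\le T$, (F4) gives
$$\int u\,\xi_T^v\,d\nu_T=\langle\nabla P_Tu(x),v\rangle=\int\langle\nabla P_{T-t}u,\omega_t^v\rangle\,d\nu_t.\tag{7}$$
Average over $t$, apply Cauchy–Schwarz and (2), and take the supremum over $\|u\|_{L^2(\nu_T)}\le1$. This gives
$$\|\xi_T^v\|^2\le\frac1{2T^2}\int_0^T\|\omega_t^v\|^2dt.\tag{8}$$
Apply (8) at the base point $Z_s$ and sum over an orthonormal basis. With $\nabla_1$ denoting the gradient in the first variable, we obtain
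$$\mathbb E|\nabla_1\log H_{T-s}(Z_s,Z_T)|^2\le\frac N{2(T-s)}-\frac1{2(T-s)^2}\int_s^TD(s,t)\,dt.\tag{9}$$

**Lemma 1.** *For $0<a<b$, we have $D(a,b)\le8\delta\,b/a$.*

*Proof.* Put $T=2b$. Conditionally on $Z_T=y$, the process has generator $\Delta+2\nabla\ell\cdot\nabla$, where $\ell(z,s)=\log H_{T-s}(z,y)$. Since $(\partial_s+\Delta)\ell=-|\nabla\ell|^2$, the process $\ell(Z_s,s)$ has drift $|\nabla\ell|^2$. Its martingale part is square integrable on $[0,a]$ by (9). Thus, using (4),
$$\int_0^a\mathbb E|\nabla\ell|^2ds=\mathbb E\log\frac{H_{T-a}(Z_a,Z_T)}{H_T(x,Z_T)}\ge\frac N2\log\frac T{T-a}-\delta.$$
On comparing with (9), the terms containing $N$ cancel:
$$\delta\ge\int_0^a\frac1{2(T-s)^2}\int_s^TD(s,t)\,dt\,ds\ge a\cdot\frac1{8b^2}\cdot b\,D(a,b).\qquad\blacksquare$$

## 4. A Poincaré inequality for Brownian bridges

**Lemma 2.** *Let $0<r<b$ and $\tau=r(b-r)/b$. If $\psi(z,y)$ is measurable, and smooth in $z$, then*
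$$\mathbb E\operatorname{Var}\big(\sin\psi(Z_r,Z_b)\mid Z_b\big)\le2\tau\,\mathbb E|\nabla_1\psi(Z_r,Z_b)|^2+4\delta.$$

*Proof.* We may assume that the right side is finite. Given $Z_b=y$, the point $Z_r$ has density
$$\rho_y(z)=H_r(x,z)H_{b-r}(z,y)/H_b(x,y).$$
By (4), (F1) and (9),
$$\mathbb E\,h(\rho_{Z_b})\le\tfrac N2\log(4\pi e\tau)+\delta,\qquad \mathbb E\,J(\rho_{Z_b})\le\frac N{2r}+\frac N{2(b-r)}=\frac N{2\tau}.\tag{10}$$
The cross term in $J$ vanishes because $\int\nabla_zH_{b-r}(z,y)\,dy=0$.

Fix $y$. Put $p_\pm=(1\pm\sin\psi)/2$, $c_\pm=\int p_\pm\rho_y$ and $\rho_\pm=p_\pm\rho_y/c_\pm$, omitting a term if $c_\pm=0$. Direct computation gives
$$\sum_\pm c_\pm J(\rho_\pm)=J(\rho_y)+\int|\nabla_1\psi|^2\rho_y.$$
Pinsker's inequality on two points gives
$$h(\rho_y)-\sum_\pm c_\pm h(\rho_\pm)=\int\sum_\pm p_\pm\log\frac{p_\pm}{c_\pm}\,\rho_y\ge2\int(p_+-c_+)^2\rho_y=\tfrac12\operatorname{Var}_{\rho_y}(\sin\psi).$$
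Apply (F3) to $\rho_\pm$ and combine these two formulas:
$$\tfrac12\operatorname{Var}_{\rho_y}(\sin\psi)\le h(\rho_y)-\tfrac N2\log(4\pi e\tau)+\tau J(\rho_y)-\tfrac N2+\delta+\tau\int|\nabla_1\psi|^2\rho_y.$$
Average over $y$ and use (10). $\blacksquare$

## 5. The three-scale inequality

**In Sections 5–8 we assume $\mathrm{AVR}(X)\ge1-10^{-6}$, so that $\delta\le1.01\cdot10^{-6}$.**

Call a family of vector fields $\omega_t\in L^2(\nu_t)$

- *forward* if $\omega_s(Z_s)=\mathbb E[W_{s,t}\,\omega_t(Z_t)\mid Z_s]$ for $s<t$;
- *backward* if it is bounded and $\omega_t(Z_t)=\mathbb E[W_{s,t}^*\,\omega_s(Z_s)\mid Z_t]$ for $s<t$.

The norm $\|\omega_t\|$ is nondecreasing in the first case and nonincreasing in the second. For bounded $u$, the fields $\nabla P_{T-t}u$, $t<T$, form a forward family. The fields $\omega_t^v$ form a backward family.

**Proposition 3.** *For a forward family, $q(t)=t^{-1/2}\|\omega_t\|^2$ satisfies*
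$$q(t)\le0.95\sup_{[t/4,\,36t]}q.$$
*For a backward family, $q(t)=t^{1/2}\|\omega_t\|^2$ satisfies*
$$q(t)\le0.95\sup_{[t/36,\,4t]}q.$$

*Proof.* By scaling, assume that $t=1$ and that $q\le1$ on the stated interval. Put $(t_0,t_1,t_2)=(\frac14,1,4)$ in the forward case and $(4,1,\frac14)$ in the backward case. The hypothesis and (1), with time ratio $9$, give
$$m:=\|\omega_{t_0}\|^2\le\tfrac12,\qquad\|\omega_{t_2}\|^2\le2,\qquad\|\omega_{t_1}\|_{10}^2\le3,\qquad\|\omega_{t_2}\|_{10}^2\le6.$$

Let $Y_i\in T_{Z_{t_0}}X$ be $W_{t_0,t_i}\omega_{t_i}(Z_{t_i})$ in the forward case and $W^*_{t_i,t_0}\omega_{t_i}(Z_{t_i})$ in the backward case. Let $\mathcal G_i$ be generated by the path between times $t_0$ and $t_i$. By the Markov property, $(Y_0,Y_1,Y_2)$ is a $(\mathcal G_i)$-martingale.

*Step 1: removing the holonomy.* If $A$ is a contraction between $N$-dimensional Euclidean spaces, then
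$$|w|^2-|Aw|^2\le\min(1,N-|A|^2)\,|w|^2.$$
The vector $\mathbb E[Y_i\mid Z_{t_0},Z_{t_i}]$ is the image of $\omega_{t_i}(Z_{t_i})$ under $A_{t_0,t_i}$ or $A^*_{t_i,t_0}$. So Hölder's inequality and Lemma 1 give
$$\|\omega_{t_i}\|^2-\big\|\mathbb E[Y_i\mid Z_{t_0},Z_{t_i}]\big\|^2\le(128\delta)^{4/5}\|\omega_{t_i}\|_{10}^2\le10^{-3}\|\omega_{t_i}\|_{10}^2.$$
Put $\Psi=\mathbb E[Y_2\mid Z_{1/4},Z_4]$. It follows that
$$\|\omega_1\|^2\le\|Y_1\|^2+0.003,\qquad\|Y_2-\Psi\|^2\le0.006.\tag{11}$$
Also $\mathbb E[\Psi\mid Z_{t_0}]=Y_0$, $\|\Psi-Y_0\|^2\le2-m$ and $\|\Psi\|_6^2\le6$.

*Step 2: contraction.* We claim that
$$\big\|\mathbb E[\Psi\mid\mathcal G_1]-Y_0\big\|^2\le\tfrac15\|\Psi-Y_0\|^2+\tfrac1{40}.\tag{12}$$

In the forward case, condition on $Z_{1/4}=z$. Apply (3) at the base point $z$, with times $3/4$ and $15/4$, to each component of $\Psi(z,\cdot)\in T_zX$. This proves (12).

In the backward case, for $\frac14\le r<4$ define $\Psi_r(\cdot,y)=K^*_{1/4,r}\Psi(\cdot,y)$, with values in $T_yX$. Then $\Psi_r(Z_r,Z_4)$ is the conditional expectation of $\Psi$ given the path over $[r,4]$. Put
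$$V(r)=\|\Psi_r(Z_r,Z_4)-Y_0\|^2=\|\Psi_r(Z_r,Z_4)\|^2-m\le2.$$
Use (5) for the components of $\Psi_r(\cdot,y)$. Apply $P_{4-t}$, evaluate at $y$, and integrate in $y$. This shows that $V$ is nonincreasing and that $V'\le-2\mathbb E|\nabla_1\Psi_r|^2$ as distributions.

Let $G$ be an independent standard Gaussian vector, viewed in $T_yX$ through a measurable orthonormal frame. Put $\lambda=1/50$ and $\psi=\lambda\langle\Psi_r,G\rangle$. With expectations now including $G$, we have $\mathbb E\operatorname{Var}(\psi\mid Z_4,G)=\lambda^2V$ and
$$\|\psi-\sin\psi\|\le\tfrac16\|\psi^3\|=\tfrac{\sqrt{15}}6\lambda^3\|\Psi_r(Z_r,Z_4)\|_6^3\le10\lambda^3.$$
Hence
$$\mathbb E\operatorname{Var}(\sin\psi\mid Z_4,G)\ge\lambda^2V-20\lambda^4\sqrt V\ge\lambda^2V-30\lambda^4.$$
Apply Lemma 2 for each $G$, with $\tau=r(4-r)/4$, and average over $G$:
$$V\le2\tau\,\mathbb E|\nabla_1\Psi_r|^2+4\delta\lambda^{-2}+30\lambda^2\le-\tau V'+\tfrac1{40}.$$
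Thus $(V(r)-\frac1{40})\,r/(4-r)$ is nonincreasing. Comparing $r=\frac14$ with $r=1$ gives (12).

*Step 3: conclusion.* Since $Y_1=\mathbb E[Y_2\mid\mathcal G_1]$, (11) and (12) give
$$\|Y_1-Y_0\|\le\sqrt{0.425-m/5}+\sqrt{0.006}.$$
Since $\|Y_1\|^2=m+\|Y_1-Y_0\|^2$ and $m\le\frac12$,
$$\|\omega_1\|^2\le0.003+\tfrac45m+0.425+2\sqrt{0.425\cdot0.006}+0.006<0.95.\qquad\blacksquare$$

## 6. Harmonic functions of low degree

**Lemma 4.** *For $v\ne0$ and $0<s\le t$,*
$$\|\xi_t^v\|^2\ge2^{-18}(s/t)^{3/2}\|\xi_s^v\|^2>0.$$

*Proof.* Put $k(t)=\|\omega_t^v\|^2$ and $I(t)=\|\xi_t^v\|^2$. The semigroup property gives $\xi_t^v=K^*_{s,t}\xi_s^v$, so $I$ is nonincreasing.

The function $Q(T)=\sup_{s\le T}\sqrt s\,k(s)$ is finite, and $Q(T)\le0.95\,Q(4T)$ by Proposition 3. So $Q(4T)$ is the supremum over $[T,4T]$, which is at most $2\sqrt T\,k(T)$. Together with (8), this gives
$$k(s)\le2\sqrt{T/s}\;k(T),\qquad I(s)\le2T^{1/2}s^{-3/2}k(T)\qquad(s\le T).\tag{13}$$
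By (7), $k(s)>0$ for small $s$. Hence $k>0$ everywhere.

By (7) with $t=T$, we have $\xi_t^v=-\operatorname{div}_f\omega_t^v$, where $\operatorname{div}_fU=\operatorname{div}U-\langle\nabla f,U\rangle$. For compactly supported vector fields, the weighted Bochner identity is
$$\int(\operatorname{div}_fU)^2d\nu_t=\int\big(\nabla_iU_j\nabla_jU_i+(\mathrm{Ric}+\nabla^2f)(U,U)\big)\,d\nu_t.\tag{14}$$
Apply it to $\chi_j\omega_s^v$ and let $j\to\infty$. Since $\|\omega^v_s\|_4^2\le k(s/3)$ by (1), for almost every $s$ we get
$$2sI(s)\ge k(s)-2s\|\nabla\omega_s^v\|^2-\|S_s\|\,k(s/3).$$
By (5) and Fubini's theorem,
$$\int_0^T2s\|\nabla\omega_s^v\|^2ds\le\int_0^T\big(k(s)-k(T)\big)ds.$$
By (6), (13) and Cauchy–Schwarz,
$$\int_0^T\|S_s\|\,k(s/3)\,ds\le2\sqrt{6\delta}\;Tk(T).$$
Therefore $\int_0^T2sI(s)\,ds\ge\frac12Tk(T)$.

Take $T=2^{10}t$. By (13), the part of this integral over $(0,t)$ is at most $\frac14Tk(T)$. The rest is at most $T^2I(t)$. So $I(t)\ge k(T)/(4T)>0$, and (13) finishes the proof. $\blacksquare$

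Let $(C,o)$ be a pointed limit of $X_i=(X,R_i^{-2}g,x)$ with $R_i\to\infty$. If $X$ is a cone, $C$ is its completion. If $X$ is complete, $C$ is a metric cone over a compact space, and the volume measures converge [CC]. In both cases the heat kernels converge locally uniformly [D, AHT].

We recall separation of variables on $C$ [D]. Let $r=d(o,\cdot)$. Then
$$H_t(o,\cdot)=e^{\delta}(4\pi t)^{-N/2}e^{-r^2/4t}.$$
Let $\phi_j$ be an orthonormal eigenbasis on the cross-section, with eigenvalues $\alpha_j(\alpha_j+N-2)$, where $0=\alpha_0<\alpha_1\le\cdots$. The functions $u_j=r^{\alpha_j}\phi_j$ are continuous and harmonic, and $P_tu_j=u_j$. The Laguerre functions
$$t^\ell L_\ell^{(\alpha_j+N/2-1)}(r^2/4t)\,u_j\qquad(j,\ell\ge0)$$
form an orthogonal basis of $L^2(\nu_{o,t})$, and $K_{s,t}$ sends each to the corresponding function at time $s$. So the squared singular values of $K_{s,t}$, based at $o$, are
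$$(s/t)^{\alpha_j+2\ell}.\tag{15}$$

**Proposition 5.** $\alpha_N\le3/2$.

*Proof.* Fix $s\le1/20$. On $X_i$, the constants and the mean-zero functions $\xi_s^v$ span a space of dimension $N+1$. By Lemma 4, the $(N+1)$-st squared singular value of $K_{s,1}$ is at least $2^{-18}s^{3/2}$.

The operator $K_{s,1}$ is unitarily equivalent to the operator on $L^2(\mathrm{vol})$ with kernel
$$\kappa_i(z,y)=H_s(x,z)^{1/2}H_{1-s}(z,y)H_1(x,y)^{-1/2}.$$
Put $a=d(x,z)$ and $b=d(z,y)$. By (F1),
$$\kappa_i^2\le C\exp\big(-4a^2-\tfrac25b^2+\tfrac14(a+b)^2\big)\le Ce^{-(a+b)^2/10},$$
with $C$ independent of $i$. The kernels thus converge locally uniformly and have uniformly small $L^2$ tails, so their singular values converge to those on the cone.

Let $\Lambda$ be the $(N+1)$-st smallest exponent in (15). We have shown that $s^\Lambda\ge2^{-18}s^{3/2}$ for all small $s$. Hence $\Lambda\le3/2$. An exponent at most $3/2$ has $\ell=0$, so $\alpha_N\le3/2$. $\blacksquare$

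## 7. Proof of Theorem A

Let $X$ be the cone over $M$, so $N=n+1$. By Lichnerowicz's estimate and Proposition 5, the harmonic functions $u_1,\dots,u_N$ have degrees in $[1,3/2]$.

Let $u$ be a nontrivial linear combination of them. Then $|\nabla u|^2\le C(1+r)$. So the local martingale in (F4) is a martingale, and $\omega_t=\nabla u$ is a forward family for every base point.

Suppose $\nabla u(x)=0$ for some $x\in X$. Then $|\nabla u|^2\le C'd(x,\cdot)$ on all of $X$. By (F1), $q(t)=t^{-1/2}\|\omega_t\|^2$ is bounded on $(0,\infty)$. Proposition 3 gives $\sup q\le0.95\sup q$. So $\nabla u\equiv0$, a contradiction.

Thus $U=(u_1,\dots,u_N):X\to\mathbb R^N$ is a local diffeomorphism. It never vanishes, because $dU(r\partial_r)=(\alpha_ju_j)_j\ne0$.

Let $\pi:\mathbb R^N\setminus\{0\}\to S^n$ be the projection along the orbits of the dilations $(y_j)\mapsto(\lambda^{\alpha_j}y_j)$. The submersion $\pi\circ U$ is constant on the rays of $X$. So it restricts to a local diffeomorphism $M\to S^n$. This is a covering because $M$ is closed, and a diffeomorphism because $S^n$ is simply connected. $\blacksquare$

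## 8. Proof of Theorem B

Take $X=M$, and let $(C,o)$ be as in Section 6. Let $U=(u_1,\dots,u_p)$ consist of all $u_j$ with $0<\alpha_j\le3/2$. By Proposition 5, $p\ge N$.

*Step 1: $U$ vanishes only at $o$.* Otherwise, by homogeneity, $U(z)=0$ for some $z$ with $r(z)=1$. Put $w_t=H_t(z,\cdot)/H_t(o,\cdot)-1$, and take norms with base point $o$.

The Harnack inequality in (F2) gives $\|w_{1/2}\|^2\le e-1$. The function $w_{1/2}$ is orthogonal to $1,u_1,\dots,u_p$, and $w_t=K^*_{1/2,t}w_{1/2}$. By (15),
$$\|w_t\|^2\le(e-1)(2t)^{-3/2}\qquad(t\ge\tfrac12).$$

Let $\psi=(r^2-d(z,\cdot)^2)/4t$. By the cosine law on a cone, $\psi$ is $(1/2t)$-Lipschitz, so $\operatorname{Var}_{\nu_{o,t}}\psi\le1/2t$. Since $P_t(r^2)(z)=1+2Nt$, the moment bound in (F1) gives $\int\psi\,d\nu_{z,t}\ge1/4t$. Bishop's inequality gives
$$\int e^\psi d\nu_{o,t}=e^\delta\int(4\pi t)^{-N/2}e^{-d(z,\cdot)^2/4t}\le e^\delta,$$
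so $\int\psi\,d\nu_{o,t}\le\delta$ by Jensen's inequality. Therefore
$$\frac1{4t}-\delta\le\int\psi\,w_t\,d\nu_{o,t}\le\sqrt{e-1}\,(2t)^{-5/4}.$$
At $2t=256$ this reads $2^{-9}-\delta\le\sqrt{e-1}\cdot2^{-10}$, which is false.

*Step 2: a test for critical points.* Let $T=36^j$ with $j\ge1$, and let $\phi$ be bounded and continuous on $X_i$. We claim that $\nabla P_{2T}\phi(z)=0$ implies
$$\operatorname{Var}_{\nu_{z,1}}(P_{2T-1}\phi)\le6\,(0.95)^j\,T^{-3/2}\operatorname{Var}_{\nu_{z,2T}}\phi.\tag{16}$$

Consider the forward family $\omega_t=\nabla P_{2T-t}\phi$ based at $z$. On $[0,T]$ it is smooth and bounded, and $\omega_0(z)=0$. So $Q(t)=\sup_{s\le t}s^{-1/2}\|\omega_s\|^2$ is finite for $t\le T$.

Proposition 3 gives $Q(t)\le0.95\,Q(36t)$ when $36t\le T$. In particular $Q(T)$ is the supremum over $[T/36,T]$, and
$$\|\omega_1\|^2\le(0.95)^jQ(T)\le6\,(0.95)^j\,T^{-1/2}\|\omega_T\|^2.$$
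By (2), the first variance in (16) is at most $2\|\omega_1\|^2$, and the second is at least $2T\|\omega_T\|^2$. This proves (16).

*Step 3: large coordinate balls.* On $C$, uniformly for $z\in\overline B(o,1)$ and unit vectors $a\in\mathbb R^p$, we have
$$\operatorname{Var}_{\nu_{z,1}}(a\cdot U)\ge c>0,\qquad\operatorname{Var}_{\nu_{z,2T}}(a\cdot U)=O(T^{3/2}).$$
Since $P_tU=U$, we can fix $j$ so that the strict reverse of (16) holds for $\phi=a\cdot U$, uniformly in $z$ and $a$. By Step 1, $4\rho:=\min_{r=1}|U|$ is positive.

Cut $U$ off far from $o$, and approximate the result uniformly by continuous compactly supported maps $\Phi_i:X_i\to\mathbb R^p$. Put $U_i=P_{2T}\Phi_i$. By the convergence of the heat kernels and their Gaussian bounds, the following hold when the cutoff radius and then $i$ are large.

- Inequality (16) fails for every $\phi=a\cdot\Phi_i$ with $|a|=1$ and every $z$ in the unit ball $B_i$ about $x$ in $X_i$.
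- We have $|U_i|\ge3\rho$ on $\partial B_i$, and $|U_i|<2\rho$ on the concentric ball of a fixed radius $\sigma>0$.

By the first property, $U_i$ is a submersion on $B_i$. So $p=N$ and $U_i$ is a local diffeomorphism there. By the second property, it maps $B_i\cap\{|U_i|<2\rho\}$ properly to the open Euclidean ball of radius $2\rho$. The component containing $x$ covers that ball, and so is diffeomorphic to $\mathbb R^N$. In the original metric, this component contains $B(x,\sigma R_i)$.

Thus every compact subset of $M$ lies in an open set diffeomorphic to $\mathbb R^N$. By the Brown–Stallings lemma [Mi], a manifold with this property is diffeomorphic to $\mathbb R^N$. $\blacksquare$

## 9. Proof of Theorem C

In this section $C_1,C_2$ are absolute constants, and we may assume $\delta\le1$. We show that nonzero curvature forces an absolute positive lower bound on $\delta$.

**The flow setting.** In case 3, put $\delta=\varepsilon_0$ and use backward time $t=-s$. Let $Z_t$ be Brownian motion for the metrics $g(-t)$, so that $H$ is the conjugate heat kernel. Let $W$ be space-time stochastic parallel transport. It is an isometry and satisfies (F4) [HaN].

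Perelman's entropy formula gives (4) and (6) at every space-time base point, with $S_t=2t(\mathrm{Ric}+\nabla^2f)-g$ [P2, HeN, CTY]. The proof of Lemma 1 used only (F4), (2), (4), the Markov property, and the heat equation in the base point. So Lemma 1 holds here. The proof of (5) for $\omega^v$ also holds, with $\Box$ replaced by the conjugate heat operator and time derivatives taken in evolving orthonormal frames.

In all three cases, Hamilton's equation for the curvature gives
$$(\partial_t+\Delta)|\mathrm{Rm}|^2\ge2|\nabla\mathrm{Rm}|^2-16|\mathrm{Rm}|^3.\tag{17}$$
In case 1 this refers to the Ricci-flat cone over $M$.

*Step 1: normalization.* Assume the curvature is nonzero. We arrange a base point $x$ and a smooth function $0\le\chi\le1$ such that
$$|\mathrm{Rm}|\le1\text{ on }\operatorname{supp}\chi,\qquad|\nabla\chi|^2+|\Delta\chi|\le C_1,\qquad\chi|\mathrm{Rm}|\ge\tfrac14\text{ at }(x,0).$$

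In case 3, rescale so that $\sup|\mathrm{Rm}|=1$, shift time, and take $\chi=1$.

In case 2, standard point selection and noncollapsed compactness give a complete nonflat Ricci-flat limit with bounded curvature and no smaller AVR. Rescale it and take $\chi=1$.

In case 1 we have $N=n+1\ge5$, since Einstein metrics have constant curvature when $n\le3$. Let $\kappa$ be the maximum of $|\mathrm{Rm}|$ on $\{r=1\}$. The norm $|\mathrm{Rm}|$ is homogeneous of degree $-2$. So at a maximum point, $\Delta|\mathrm{Rm}|^2\le(24-4N)\kappa^2$ and $|\nabla\mathrm{Rm}|^2\ge4\kappa^2$. By (17),
$$\kappa\ge(N-4)/4\ge N/20.$$
Take $\chi=\eta(r/\sqrt\kappa)$, where $\eta$ is a fixed function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then $|\nabla\chi|^2+|\Delta\chi|$ is at most an absolute multiple of $N/\kappa\le20$. Take $x$ on a maximizing ray at $r=2\sqrt\kappa$.

Put $F=\chi\,\mathrm{Rm}$. By (17), $(\partial_t+\Delta)|F|^2\ge|\nabla F|^2-C_2$. Fix $a=1/(96C_2)$. Itô's formula gives
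$$\mathbb E|F|^2(Z_t)\ge\tfrac1{32}\quad(0\le t\le3a),\qquad\int_0^{3a}\mathbb E|\nabla F|^2(Z_t)\,dt\le2.\tag{18}$$

*Step 2: testing the curvature.* Restart the process at $z=Z_a$. For $t\in[a,2a]$, take $\nu_t$, $f$, $S_t$ and all norms with respect to this new base point. Put $A^\alpha=\omega_t^{e_\alpha}$ for an orthonormal basis $e_\alpha$ at $z$. The matrix $A=(A^\alpha_k)$ has operator norm at most $1$.

Multiply the Ricci identity for $(\nabla_i\nabla_j-\nabla_j\nabla_i)A_k^\alpha$ by $F_{ijkl}A_l^\alpha$, sum, and integrate by parts. This gives
$$\int\chi R_{ijkl}R_{ijkm}A_l^\alpha A_m^\alpha\,d\nu_t=2\left|\int\Big((\operatorname{div}_fF)_{jkl}\,\nabla_jA_k^\alpha\,A_l^\alpha+F_{ijkl}\,\nabla_jA_k^\alpha\,\nabla_iA_l^\alpha\Big)d\nu_t\right|.$$
The cutoffs $\chi_j$ justify this for almost every $(z,t)$, because $F$ and $A$ are bounded and $\nabla F,\nabla A,\nabla f\in L^2(\nu_t)$.

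The tensor $g_{lm}-A_l^\alpha A_m^\alpha$ is nonnegative and has trace $N-|A|^2$. Also $|F|^2\le\chi|\mathrm{Rm}|^2\le1$. By Cauchy–Schwarz,
$$\|F\|^2\le\big(N-\|A\|^2\big)+2\|\operatorname{div}_fF\|\,\|\nabla A\|+2\|\nabla A\|^2.\tag{19}$$

Now use (14) for $F$, viewed as a vector field with values in $3$-tensors. There are three additional curvature terms, of the form $R_{ijkp}F_{iplm}F_{jklm}$. Each is bounded by $|\mathrm{Rm}||F|^2\le1$. Hence
$$\|\operatorname{div}_fF\|^2\le\|\nabla F\|^2+\frac{1+\|S_t\|}{2t}+3.$$
By (6) and (18), $\mathbb E\int_a^{2a}\|\operatorname{div}_fF\|^2dt$ is at most an absolute constant $L$, where $\mathbb E$ averages over $z$. By Lemma 1 and (5),
$$\mathbb E\big(N-\|A\|^2\big)\le D(a,3a)\le24\delta,\qquad2\,\mathbb E\int_a^{2a}\|\nabla A\|^2dt\le24\delta.$$
Integrating (19) over $t$ and $z$, and using (18), we obtain
$$\frac a{32}\le24(a+1)\delta+2\sqrt{12L\delta}.$$
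This is an absolute positive lower bound for $\delta$.

So the curvature vanishes when $\varepsilon_0$ is a sufficiently small absolute constant. This proves case 3. In case 2, a complete flat manifold with positive AVR is Euclidean space. In case 1, $M$ has constant curvature $1$ and more than half the volume of $S^n$, so it is the round sphere. $\blacksquare$
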